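\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Explicit exponents for nodal sets]{Explicit exponents for the size of nodal sets on Gevrey and smooth Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the nodal volume of an eigenfunction on an $n$-dimensional $G^s$ manifold by an explicit power of the eigenvalue, smaller than both $s/2$ and $(n-1)/2$. For smooth metrics we obtain $\lambda^{(n-1)/2+\ep}$. We also show that Yau's upper bound fails in every class $G^s$ with $s>1$, and that $s/2$ is the best exponent valid in all dimensions.
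\end{abstract}

\maketitle

\section{Introduction}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge3$, $\psi_\lambda\not\equiv0$ is a real solution of $-\Delta_g\psi_\lambda=\lambda\psi_\lambda$ with $\lambda\geq1$, and $Z_{\psi_\lambda}$ is its zero set. Yau \cite{Y} conjectured that $\Hn(Z_{\psi_\lambda})\le C\sqrt\lambda$. This holds for analytic metrics, by Donnelly and Fefferman \cite{DF}. For smooth metrics, Logunov \cite{Lo} proved the bound $C\lambda^\alpha$ with an unspecified $\alpha=\alpha(n)$. Recent preprints of OpenAI prove the conjecture for smooth surfaces \cite{O1}, disprove it for smooth metrics in dimensions three and four \cite{O2}, and give a smooth five-dimensional example with nodal volume above $\lambda^{1/2+\ep_0}$ for some $\ep_0>0$ \cite{O3}. For metrics in the Gevrey class $G^s$, Hezari \cite{He} obtained $C\lambda^{s/2}$. Li \cite{Li} lowered this exponent to a number that is bounded in $s$. It is defined through two unspecified constants in Logunov's cube counting theorem.

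Our first result gives an explicit exponent. For $s\geq1$, let $\vartheta_n(s)\in(0,1)$ be the positive root of
\begin{equation}\label{root}
s\vartheta^2+(s+n-2)\vartheta=n-2,\qquad\text{and put}\qquad \alpha_n(s)=\frac{1+(s-1)\vartheta_n(s)}2 .
\end{equation}

\begin{theo}\label{main}
If $(M,g)$ is of class $G^s$, $s>1$, then for every $\ep>0$,
$$\Hn(Z_{\psi_\lambda})\le C(M,g,s,\ep)\,\lambda^{\alpha_n(s)+\ep}.$$
\end{theo}

From \eqref{root} one sees that
\begin{equation}\label{simple}
\alpha_n(s)<\frac s2\cdot\frac{n-1}{s+n-2}<\min\Big\{\frac s2,\frac{n-1}2\Big\}.
\end{equation}
For instance $\alpha_3(2)=(1+\sqrt{17})/8<0.641$, where \cite{He} gives $1$. See Remark \ref{compare} for a comparison with \cite{Li}. The proof also covers $s=\infty$, where to our knowledge no explicit exponent was available.

\begin{theo}\label{smooth}
If $(M,g)$ is $C^\infty$, then $\Hn(Z_{\psi_\lambda})\le C(M,g,\ep)\,\lambda^{\frac{n-1}2+\ep}$ for every $\ep>0$.
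\end{theo}

For Denjoy--Carleman classes, defined in the next section, we have:

\begin{theo}\label{general}
If $(M,g)\in C^\M$ and $k=\lfloor\sqrt\lambda\rfloor$, then for every $\ep>0$,
$$\Hn(Z_{\psi_\lambda})\le C\sqrt\lambda\,\big(\M_k^{1/k}\big)^{\vartheta_n(1)+\ep}.$$
\end{theo}

The last exponent is $1$ in \cite{He} and an unspecified number below $1$ in \cite{Li}. In the quasianalytic class $\M_k=\log^k(k+e)$ and in dimension three, we get $C\sqrt\lambda\,(\log(\lambda+e))^{\sqrt2-1+\ep}$.

One would like to know whether Gevrey regularity actually implies Yau's bound. It does not, and in high dimensions the failure is as large as Hezari's theorem allows.

\begin{theo}\label{sharp}
Let $s>1$ and $\ep>0$. For every sufficiently large $n$ there is a closed connected $G^s$ Riemannian manifold of dimension $n$ with a sequence of eigenfunctions such that $\lambda_j\to\infty$ and
$$\Hn(Z_{\psi_{\lambda_j}})\ge\lambda_j^{\frac s2-\ep}.$$
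\end{theo}

Thus the optimal exponent for $G^s$ is below $s/2$ in each dimension and tends to $s/2$ as $n\to\infty$, as does $\alpha_n(s)$. Since $s$ is arbitrary, the optimal exponent for smooth metrics tends to infinity with $n$. In particular, no polynomial bound holds with an exponent independent of the dimension.

The upper bounds come from limits of normalized logarithms of eigenfunctions. Such limits are used in \cite{O1}, where a Carleman estimate shows that they are subharmonic. For $n\geq3$ they satisfy only a degenerate nonlinear inequality. Our main new tool is a monotonicity formula for that inequality. It was suggested by Kiselman's partial Legendre transform \cite{Ki} and by the Calder\'on--Zygmund theorem on higher gradients of harmonic functions \cite{CZ}. The passage from doubling indices to nodal volume is a stopping time argument like the one in \cite{Li}.

The proof of Theorem \ref{sharp} follows the general plan of \cite{O3}: a multiscale weight, wave packets below it, gluing to a highest weight spherical harmonic, correction of the operator, and iteration through simple eigenvalues. The new ingredients are a weight that loses almost no amplitude from one scale to the next, and a vector-valued correction that can be estimated sharply in $G^s$.

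We do not determine the optimal exponent in any fixed dimension, and the dimensions in Theorem \ref{sharp} are very large. Our construction uses cutoffs, so it leaves Yau's bound open in the quasianalytic case.

\section{Local estimates in the ultradifferentiable setting}

\subsection{The classes and the doubling index}
Let $\M=(\M_k)$ be nondecreasing and logarithmically convex, with $\M_0=1$ and $\M_{j+k}\le H^{j+k}\M_j\M_k$ for some $H$. A function is in $C^\M$ if locally $|\partial^\alpha f|\le CA^{|\alpha|}|\alpha|!\,\M_{|\alpha|}$. A Riemannian manifold is in $C^\M$ if its transition maps and metric coefficients are. The class $G^s$ corresponds to $\M_k=k!^{s-1}$. The numbers $m_k=\M_k^{1/k}$ are nondecreasing and satisfy $m_{2k}\le Hm_k$.

For a geodesic ball $B$ of small radius $r(B)$, put
$$\N(B)=\log\big(\sup\nolimits_{10B}|\psi_\lambda|\big/\sup\nolimits_B|\psi_\lambda|\big).$$
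By \cite{DF}, on every smooth closed manifold
\begin{equation}\label{DF}
\N(B)\le C\sqrt\lambda\qquad\text{for all such balls.}
\end{equation}

\subsection{Nodal sets in small balls}
Fix a finite atlas, in the relevant class, in which $\frac14\le g\le4$. The next lemma is a version of the local estimate in \cite{Li}. The zero counting goes back to \cite{DF,Lin}.

\begin{lemm}\label{local}
Given $C_0$, there are $C_1,C$ with the following property. Let $r=r(B)$ be small and $\nu\ge1+\N(B)+\sqrt\lambda\,r$. Suppose that in a chart containing $10B$ every coefficient $a$ of $\Delta_g$ satisfies $r^{|\alpha|}|\partial^\alpha a|\le C_0|\alpha|!$ for $|\alpha|\le C_1\nu$. Then $\Hn(Z_{\psi_\lambda}\cap B)\le C\nu r^{n-1}$.
\end{lemm}

On a $C^\M$ manifold the hypothesis on the coefficients holds when $r\,m_{\lceil\nu\rceil}\le c$. On a smooth manifold it holds when $r$ is small in terms of $\nu$.

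\begin{proof}
Rescaling by $r$ gives a function $v$ on the Euclidean ball $B_5$, which we normalize so that $|v|\le1$ and $\sup_{B_2}|v|\ge e^{-\nu}$. The function $h=e^{\sqrt\lambda rt}v$ solves an elliptic equation $Lh=0$, with no zeroth order term, in $\Omega=B_5\times(-5,5)$, and $|h|\le e^{5\nu}$.

Put $d=\min(1,\dist(\cdot,\partial\Omega))$ and $n_j=\max_{|\alpha|=j}\sup d^j|\partial^\alpha h|/j!$. For $|\alpha|=j\le C_1\nu$, Leibniz's rule gives
$$|L\partial^\alpha h|\le Cj!\,(j+1)^2d^{-j-1}\sum_{i\le j+1}n_i.$$
The interior gradient estimate on balls of radius $\eta d/(j+1)$ then gives $n_{j+1}\le C\eta^{-1}n_j+C\eta\sum_{i\le j+1}n_i$. With $\eta$ small we obtain $n_j\le C^jn_0$. So the directional derivatives of $v$ of order $j\le C_1\nu$ are at most $C_2^jj!\,e^{5\nu}$ on $B_4$, where $C_2\geq 1$ does not depend on $C_1$.

Cover $B_2$ by boundedly many balls $D$ of radius $(2eC_2)^{-1}$. By the three ball inequality for $h$ (see \cite{GL}), each ball of a fixed radius in $B_3$ contains a point where $|v|\ge e^{-C\nu}$. Choose such points $y_0,\dots,y_n\in D$ near the vertices of a regular simplex. If a line through $y_i$ contains $j\le C_1\nu$ zeros in $D$, Rolle's theorem gives $|v(y_i)|\le e^{5\nu-j}$. For $C_1$ large, such a line therefore contains at most $C\nu$ zeros in $D$.

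The set $\{v=|\nabla v|=0\}$ is $\Hn$-null \cite{HS}. On the rest of the zero set let $\mathbf n$ be the unit normal. The area formula for the radial projection from $y_i$ gives
$$\int_{\{v=0\}\cap D}|\mathbf n\cdot(x-y_i)|\,|x-y_i|^{-n}\,d\Hn\le C\nu.$$
Since $\sum_i|\mathbf n\cdot(x-y_i)|\ge c$, the lemma follows.
\end{proof}

\section{Proof in the Gevrey and smooth cases}
For $0<q<2$ define the increasing function
$$p_n(q)=\frac{q(n-q)}{2-q}=q+\frac{(n-2)q}{2-q}.$$
Then $p_n(1)=n-1$, and \eqref{root} says that $p_n(1-\vartheta_n(s))=2\alpha_n(s)$. All three upper bounds follow from the next lemma, which needs only smoothness.

\begin{lemm}\label{main lemma}
Let $0<q<2$ and $p>p_n(q)$. There are $\rho\in(0,1)$ and $K\geq1$ such that the following holds with $\nu(B)=\N(B)+K\sqrt\lambda\,r(B)$. Every ball $B$ with $r(B)\le1/K$ and $\nu(B)\ge K$ is covered by at most $C(n)\rho^{-n}$ balls $B'$ of radius $\rho\,r(B)$, called its children, with
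$$\sum_{B'}\nu(B')^p\le\rho^{q-n}\,\nu(B)^p .$$
\end{lemm}

We first derive the theorems. Let $\mathcal G_0$ be a fixed finite cover of $M$ by balls of a small radius $r_0$. Given $\mathcal G_j$, declare \emph{active} some of its balls with $\nu(B)\ge K$, and let $\mathcal G_{j+1}$ consist of their children. The balls in $\mathcal G_j$ have radius $r_j=\rho^jr_0$. By \eqref{DF} and the lemma,
\begin{equation}\label{moment}
\sum_{B\in\mathcal G_j}\nu(B)^p\le C\lambda^{p/2}r_j^{q-n}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorems \ref{main} and \ref{smooth}}]
In the Gevrey case take $\sigma=1/(s-1)$, $q=1-\vartheta_n(s)$ and $p=2\alpha_n(s)+2\ep$. In the smooth case take $\sigma=0$, $p=n-1+2\ep$, and $q$ slightly larger than $1$. In both cases
$$p>p_n(q),\qquad q-1+(p-1)\sigma>0.$$
Declare $B\in\mathcal G_j$ active if $\nu(B)>K\rho^{-j\sigma}$. By \eqref{moment} there are at most $C\lambda^{p/2}r_j^{q-n+p\sigma}$ active balls in $\mathcal G_j$. This number times $r_j^{n-1}$ tends to zero, so the inactive balls cover $M$ up to an $\Hn$-null set.

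If $r_0$ is small, Lemma \ref{local} applies to every inactive ball in $\mathcal G_j$ with $\nu=2K\rho^{-j\sigma}$. Indeed, in the Gevrey case $r_jm_{\lceil\nu\rceil}\le CK^{s-1}r_0$, and in the smooth case $\nu=2K$ is fixed. Such a ball contains nodal volume at most $Cr_j^{n-1-\sigma}$, and for $j\geq1$ it is a child of an active ball. Therefore
$$\Hn(Z_{\psi_\lambda})\le C+C\lambda^{p/2}\sum_{j\ge0}r_j^{\,q-1+(p-1)\sigma}\le C\lambda^{p/2}.\qedhere$$
\end{proof}

\begin{rema}\label{compare}
Li's exponent is $p_s/2$, where
$$B_0^{(p_s-1)/(s-1)}=\tfrac12+(B_0-\tfrac12)(1+c_0)^{-p_s}.$$
Here $B_0\ge2$ and $c_0\in(0,1)$ come from \cite[Theorem 5.1]{Lo} in dimension $n+1$: among the $B_0^{n+1}$ subcubes of a cube with large doubling index, fewer than $B_0^n/2$ retain the fraction $1/(1+c_0)$ of that index. With $L=\log B_0/\log(1+c_0)$, the equation implies $p_s>sL/(s+L-1)$. By \eqref{simple}, our exponent is smaller for all $s$ as soon as $L\ge n-1$. The constants in \cite{Lo} are not computed. However, the functions $\Re(x_1+ix_2)^N$, with axis on the grid, force $4B_0^{n-1}<B_0^n/2$ and hence $L>3$. So for $n=3,4$, no choice of those constants reaches Theorem \ref{main}.
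\end{rema}

\section{Proof of the estimate on moments of the doubling index}
We deduce Lemma \ref{main lemma} from a statement about limit functions, which is proved in the next section. Call an upper semicontinuous $\phi:B_{10}\subset\R^n\to[-\infty,0]$ a \emph{profile} if $\max_{\overline B_1}\phi\ge-1$ and the following holds. Whenever a smooth $\Psi$ touches $\phi$ from above at a point where $\nabla\Psi\neq0$, and $e=\nabla\Psi/|\nabla\Psi|$, then at that point
\begin{equation}\label{sub}
D^2\Psi(e,e)+D^2\Psi(\tau,\tau)\ge0\quad\text{for some unit vector }\tau\perp e .
\end{equation}
For $0<\rho<1/100$ and $x\in B_2$ put
$$\omega_\rho(x)=\max_{\overline B(x,12\rho)}\phi-\max_{\overline B(x,\rho/2)}\phi,$$
with the value $\infty$ if the second maximum is $-\infty$.

\begin{prop}\label{osc}
If $0<q<2$ and $p>p_n(q)$, then $\int_{B_2}\omega_\rho^p\,dx\le C(n,p,q)\,\rho^q$ for every profile.
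\end{prop}

Profiles arise as follows. Suppose that metrics $g_j$ on $B_{10}$ converge smoothly to the Euclidean one, and that
\begin{equation}\label{seq}
(\Delta_{g_j}+c_j)u_j=0,\quad \sup_{B_{10}}|u_j|=1,\quad\sup_{B_1}|u_j|\ge e^{-\nu_j},\quad\nu_j\to\infty,
\end{equation}
with constants $0\le c_j=o(\nu_j^2)$. Let $\phi_j=\nu_j^{-1}\log|u_j|$. Pass to a subsequence along which $\sup_U\phi_j$ converges for every $U$ in a countable base of open sets, and put $\phi(x)=\inf_{U\ni x}\lim_j\sup_U\phi_j$. Then $\phi$ is upper semicontinuous, and for compact $F$, open $U$ and continuous $\Psi$,
\begin{equation}\label{hypo}
\limsup_j\max_F(\phi_j-\Psi)\le\max_F(\phi-\Psi),\qquad\liminf_j\sup_U(\phi_j-\Psi)\ge\sup_U(\phi-\Psi).
\end{equation}

\begin{lemm}\label{limit}
The function $\phi$ is a profile.
\end{lemm}

\begin{proof}
Only \eqref{sub} needs proof. Its failure is H\"ormander's pseudoconvexity condition \cite[Chapter VIII]{Ho}, and we derive the corresponding Carleman estimate; compare \cite{O1} for $n=2$.

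Suppose that \eqref{sub} fails at $y$. Adding $|x-y|^4$ to $\Psi$, we make the contact strict. Choose $m\in\R$ and $\eta>0$ such that, at $y$, $D^2\Psi(e,e)<-m-\eta$ and $D^2\Psi(\tau,\tau)<m$ for all unit $\tau\perp e$. Near $y$ and for large $j$, in the metric $g_j$,
$$\nabla^2\Psi(\nabla\Psi,\nabla\Psi)\le-(m+\eta)|\nabla\Psi|^2,\qquad\nabla^2\Psi(\xi,\xi)\le m|\xi|^2+C(\xi\cdot\nabla\Psi)^2 .$$
Drop the index $j$ and write $e^{-\nu\Psi}(\Delta+c)e^{\nu\Psi}=S+A$, with $S=\Delta+c+\nu^2|\nabla\Psi|^2$ and $A=\nu(2\nabla\Psi\cdot\nabla+\Delta\Psi)$. For $v$ supported near $y$, integration by parts gives
\begin{align*}
2\langle Sv,Av\rangle&=-4\nu\int\nabla^2\Psi(\nabla v,\nabla v)-4\nu^3\int\nabla^2\Psi(\nabla\Psi,\nabla\Psi)v^2+\nu\int(\Delta^2\Psi)v^2\\
&\ge4\eta\nu^3\big\||\nabla\Psi|v\big\|^2+4\nu m\big(\langle Sv,v\rangle-c\|v\|^2\big)-C\nu^{-1}\|Av\|^2-C\nu\|v\|^2 .
\end{align*}
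Adding $\|Sv\|^2+\|Av\|^2$ and using $c=o(\nu^2)$, we get $\nu^3\|v\|^2\le C\|(S+A)v\|^2$.

Take $v=e^{-\nu\Psi}\chi u$, where $\chi$ is a cutoff equal to $1$ near $y$. Then $(S+A)v=e^{-\nu\Psi}[\Delta,\chi]u$. By \eqref{hypo}, the strict contact, and elliptic estimates on balls of radius $1/\nu$, this function is exponentially small in $\nu$, whereas $\|v\|\ge e^{-o(\nu)}$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{main lemma}}]
Fix $q'\in(q,2)$ with $p>p_n(q')$. Let $\{z_i\}$ be a maximal $\rho/2$-separated subset of $\overline B_1$. The children of $B(x,r)$ are the balls $B^i=B(\exp_x(rz_i),\rho r)$, and they cover it when $r$ is small.

Suppose that, for a given $\rho$, no $K$ works. We obtain $K_j\to\infty$, eigenfunctions, and balls $B_j$ violating the conclusion. Put $\nu_j=\nu(B_j)\ge K_j$. In normal coordinates rescaled by $r(B_j)$, the normalized eigenfunctions satisfy \eqref{seq}, since $c_j=\lambda_jr(B_j)^2\le\nu_j^2/K_j^2$. Let $\phi$ be a limiting profile. By \eqref{hypo},
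$$\limsup_j\frac{\N(B_j^i)}{\nu_j}\le\omega_\rho(x)\qquad\text{for all }x\in B(z_i,\rho/4).$$
These balls are disjoint, and $\nu(B_j^i)\le\N(B_j^i)+\rho\nu_j$. Proposition \ref{osc} now gives
$$\rho^{q-n}\le\limsup_j\sum_i\big(\nu(B^i_j)/\nu_j\big)^p\le C(n,p,q')\,(\rho^{q'-n}+\rho^{p-n}).$$
Since $p>q'>q$, this is false for small $\rho$.
\end{proof}

\section{Proof of the oscillation estimate for profiles}
Let $\phi$ be a profile. For $|x|<3$ and $\ell<1$ write $t=e^\ell$, and set
$$\Phi(x,\ell)=\max_{|y|\le9}\Big(\phi(y)-\frac{|x-y|^2}{2t}\Big),\qquad\nu=\partial_\ell\Phi .$$
Below, $\nabla$ and $\Delta$ act on $x$. Since $\Phi\ge-1-8/t$, every maximizer satisfies $|x-y|^2<22$, and so lies in $B_9$. The function $\Phi$ is locally semiconvex in $(x,\ell)$. By Alexandrov's theorem it is twice differentiable almost everywhere, its gradient is differentiable at such points, and the singular part of its Hessian is nonnegative. Where $\Phi$ is differentiable, the maximizer is $y=x+t\nabla\Phi$, and $\nu=|x-y|^2/2t=\frac t2|\nabla\Phi|^2$. Differentiating this identity gives, almost everywhere,
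\begin{equation}\label{HJ}
\nabla\nu=tD_x^2\Phi\,\nabla\Phi,\qquad\nu_\ell=\nu+t\nabla\Phi\cdot\nabla\nu .
\end{equation}

The next lemma converts \eqref{sub} into a family of linear inequalities with constant coefficients.

\begin{lemm}\label{linear}
For $z\in\R^n$ and $0\le\gamma\le2$, almost everywhere and in the sense of distributions,
\begin{equation}\label{lin}
\Delta\Phi+2z\cdot\nabla\nu+|z|^2\nu_\ell+\gamma z\cdot\nabla\Phi+\frac{n-2+\gamma}t\ge0 .
\end{equation}
\end{lemm}

\begin{proof}
The second order part is $\sum_i(\partial_i+z_i\partial_\ell)^2\Phi$, whose singular part is nonnegative. So it suffices to argue almost everywhere. On $\{\nabla\Phi=0\}$ we have $\nu=0$, the full Hessian vanishes almost everywhere, and \eqref{lin} is clear.

Consider a point of twice differentiability with $\xi=\nabla\Phi\ne0$. Let $e=\xi/|\xi|$, $H=I+tD^2_x\Phi\ge0$, and $H_\eta=H+\eta I$ with $\eta>0$. We write $H[v]=Hv\cdot v$. For small $h$ and $k$,
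$$\phi(y+h)\le\Phi(x+k,\ell)+\frac{|t\xi+h-k|^2}{2t}\le\phi(y)+\xi\cdot h+\frac{H_\eta[k]-2h\cdot k+|h|^2}{2t}.$$
The choice $k=H_\eta^{-1}h$ gives a test function with gradient $\xi$ and Hessian $(I-H_\eta^{-1})/t$. By \eqref{sub} there is a unit $\tau\perp e$ with
\begin{equation}\label{inv}
H_\eta^{-1}[e]+H_\eta^{-1}[\tau]\le2 .
\end{equation}
Take an orthonormal basis with $e_1=e$ and $e_2=\tau$, and put $v=t|\xi|z$. By \eqref{HJ},
\begin{equation}\label{quad}
t\big(\Delta\Phi+2z\cdot\nabla\nu+|z|^2\nu_\ell\big)=\sum_iH[e_i+v_ie]-n-2v_1-\tfrac12|v|^2 .
\end{equation}
We use the inequality $H_\eta[w]\ge2w\cdot\zeta-H_\eta^{-1}[\zeta]$ with $w=e_i+v_ie$ and $\zeta=\zeta_i$, where
$$\zeta_1=\pm(ce-d\tau),\qquad\zeta_2=de+c\tau,\qquad\zeta_i=\tfrac12v_ie\quad(i\ge3).$$
Here $2c=|1+v_1|+1$, $2d=v_2$, and $\pm$ is the sign of $1+v_1$. By \eqref{inv}, $H_\eta^{-1}[\zeta_1]+H_\eta^{-1}[\zeta_2]\le2(c^2+d^2)$ and $H_\eta^{-1}[\zeta_i]\le v_i^2/2$ for $i\geq3$. Hence
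$$\sum_iH_\eta[e_i+v_ie]\ge2(c^2+d^2)+\tfrac12\sum_{i\ge3}v_i^2=1+v_1+|1+v_1|+\tfrac12|v|^2 .$$
Neither end of this inequality depends on $\tau$, so we may let $\eta\to0$. Since $tz\cdot\nabla\Phi=v_1$, identity \eqref{quad} shows that $t$ times the left side of \eqref{lin} is at least $|1+v_1|+(\gamma-1)(1+v_1)\ge0$.
\end{proof}

Letting $|z|\to\infty$ shows that $\nu$ is nondecreasing in $\ell$. It is bounded for $0<\ell<1$, so almost everywhere
\begin{equation}\label{bdd}
0\le\nu\le C,\qquad|\nabla\Phi|\le Ct^{-1/2}.
\end{equation}

\begin{lemm}\label{mono}
Let $0<\beta<1$, $\gamma=1-\beta$ and $b=n-2+\gamma$. If $m>\beta b/\gamma$, then
$$\int_{-\infty}^0\int_{B_2}\nu^m\,t^{-\beta}\,dx\,d\ell\le C(n,\beta,m).$$
\end{lemm}

\begin{proof}
Put
$$\mathcal J=t\big(\nu_\ell\Delta\Phi-|\nabla\nu|^2-\gamma\nabla\nu\cdot\nabla\Phi\big)+b\nu_\ell .$$
The inequality \eqref{lin} with parameter $0$ is quadratic in $z$, and its discriminant gives $\nu_\ell(\Delta\Phi+(n-2)/t)\ge|\nabla\nu|^2$. Together with \eqref{HJ}, this shows that
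\begin{equation}\label{Jae}
\mathcal J\ge\gamma\nu\quad\text{almost everywhere.}
\end{equation}

Now mollify $\Phi$ in $(x,\ell)$ at scale $\ep$. The mollification satisfies \eqref{bdd}, and it satisfies \eqref{lin} with $b$ replaced by a constant $b_\ep\to b$. Define $\mathcal J_\ep$ from the mollification and $b_\ep$. The choice $z=0$ and the discriminant give, for the mollification,
$$t\Delta\Phi+b_\ep\ge0,\qquad\nu_\ell(\Delta\Phi+b_\ep/t)\ge|\nabla\nu+\tfrac\gamma2\nabla\Phi|^2 .$$
Hence $\mathcal J_\ep\ge0$ everywhere. Also $\mathcal J_\ep\to\mathcal J$ almost everywhere.

Let $F(\nu)=\nu^{m+1}/(\nu+\delta)$ with $\delta>0$. This function is $C^1$ on $[0,\infty)$ and satisfies $\nu F'\ge mF$. Let $\chi\in C_c^\infty(B_{5/2})$ equal $1$ on $B_2$. For the mollification define
$$\mathcal E(\ell)=t^{-\beta}\int\chi^2F(\nu)\,(t\Delta\Phi+b_\ep)\,dx\ \ge0 .$$
Then $\mathcal E(0)\le C\int\chi^2(\Delta\Phi+b_\ep)\le C$. Since $\partial_\ell(t^\gamma\Delta\Phi)=t^\gamma\Delta(\nu+\gamma\Phi)$, one integration by parts gives the monotonicity formula
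\begin{equation}\label{formula}
\mathcal E'=t^{-\beta}\int\chi^2\big(F'\mathcal J_\ep-\beta b_\ep F\big)\,dx-t^\gamma\int F\,\nabla(\chi^2)\cdot\nabla(\nu+\gamma\Phi)\,dx .
\end{equation}
In the last integral, $F\nabla\nu$ is the gradient of a bounded function, so it contributes $O(t^\gamma)$. By \eqref{bdd}, for every $\eta>0$ the other part is at most
$$Ct^{-\beta}\int F|\chi|\,t^{1/2}\,dx\le\eta\,t^{-\beta}\int\chi^2F\,dx+C_\eta t^\gamma .$$
Integrate \eqref{formula} over $\ell_1<\ell<0$ and let $\ep\to0$. Fatou's lemma applies because $F'\mathcal J_\ep\ge0$. Using \eqref{Jae} and $\nu F'\ge mF$, we obtain
$$(\gamma m-\beta b-\eta)\int_{\ell_1}^0\int\chi^2F(\nu)\,t^{-\beta}\,dx\,d\ell\le C_\eta ,$$
uniformly in $\ell_1$ and $\delta$. Take $\eta=(\gamma m-\beta b)/2$, and let $\delta\to0$ and $\ell_1\to-\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{osc}}]
Take $\beta=q/2$. Then $\beta+\beta b/\gamma=p_n(q)$, so we can choose $m$ as in Lemma \ref{mono} with $m+\beta<p$.

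Let $\omega\ge288\rho^2$ and $t_\omega=144\rho^2/\omega$. Suppose that $\omega_\rho(x)\ge\omega$ and $t_\omega\le t\le2t_\omega$. A maximizer with $|x-y|\le\rho/2$ would give
$$\max_{\overline B(x,\rho/2)}\phi\ge\Phi(x,\ell)\ge\max_{\overline B(x,12\rho)}\phi-\frac\omega2,$$
which is impossible. Hence $\nu\ge\rho^2/8t\ge c\,\omega$. By \eqref{bdd}, $\omega_\rho\le C$ almost everywhere, and by Lemma \ref{mono},
$$|\{x\in B_2:\omega_\rho\ge\omega\}|\le C\omega^{-m}t_\omega^\beta=C\omega^{-m-\beta}\rho^q .$$
The last bound is trivial for $\omega<288\rho^2$. Integrating it against $\omega^{p-1}d\omega$ over $(0,C)$ proves the proposition.
\end{proof}

\section{Proof in the Denjoy--Carleman case}
\begin{proof}[\textbf{Proof of Theorem \ref{general}}]
Take $p=1$ and $q=1-\vartheta_n(1)-\ep$, with $\ep$ small. Then $p_n(q)<1$. By \eqref{DF}, all balls have $\nu(B)\le C\sqrt\lambda$. Let $j_*$ be the first index with $r_{j_*}m_k\le c$. If $c$ is small, Lemma \ref{local} applies to every ball of $\mathcal G_{j_*}$ with $\nu=1+\nu(B)$.

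For $j<j_*$ declare active all balls with $\nu(B)\ge K$. If $r_0$ is small, Lemma \ref{local} applies to the inactive ones with $\nu=2K$. By \eqref{moment}, both the number of balls in $\mathcal G_j$ and the sum of their $\nu(B)$ are at most $C\sqrt\lambda\,r_j^{q-n}$. Thus
$$\Hn(Z_{\psi_\lambda})\le C\sqrt\lambda\sum_{j\le j_*}r_j^{q-1}\le C\sqrt\lambda\;m_k^{1-q}.\qedhere$$
\end{proof}

\section{Proof of the lower bound}
The rest of the paper is independent of Sections 2--6. Given $s$ and $\ep$, fix $\theta\in(0,s-1)$ close to $s-1$, and then $0<\kappa<\min(\frac1{10},s-1)$ so small that
\begin{equation}\label{param}
1-2\kappa-3\kappa\theta>\frac{\theta+3\kappa}{s-1-\kappa},\qquad\alpha:=\frac{1+(1-5\kappa)\theta}2>\frac s2-\ep .
\end{equation}
Let $X=S^2\times\T^d$ with the standard metric, where $\T=\R/2\pi\mathbb Z$, and write $z=y_1+iy_2$ for $y\in S^2$. Let $\mathcal V$ be the space of $G^{1+\kappa}$ functions on $X$, with values in the real symmetric $k\times k$ matrices, that are compactly supported in $\{|z|<1/4\}$. In a fixed finite atlas of relatively compact analytic charts put $\|V\|_s=\sup_{x,\beta}|\partial^\beta V(x)|/|\beta|!^s$. This is finite on $\mathcal V$. For $u\ne0$ we write $\hat u=u/|u|$.

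\begin{prop}\label{step}
There are $d$ and $k\ge3$ with the following property. For every $V\in\mathcal V$ and $\delta>0$ there are $W\in\mathcal V$ with $\|W\|_s<\delta$, a number $\lambda>1/\delta$, and a nowhere vanishing $u\in G^{1+\kappa}(X;\R^k)$ such that
$$(-\Delta+V+W)u=\lambda u,\qquad\int_X|\nabla\hat u|\ge\lambda^\alpha .$$
\end{prop}

We postpone its proof to the last two sections.

\begin{proof}[\textbf{Proof of Theorem \ref{sharp}}]
\emph{A single potential.} We first check that $\lambda$ can be made a simple eigenvalue. Suppose that $V+W$ is supported in $\{|z|\le\rho\}$, with $\rho<1/4$. Let $\chi\ge0$ be a $G^{1+\kappa}$ function that is supported in $\{|z|<1/4\}$ and positive on $\{|z|\le\rho\}$. Put $P=\chi(|u|^2I-u\otimes u)$, so that $P\geq0$ and $Pu=0$.

If $v$ is in the eigenspace of $\lambda$ and $\langle Pv,v\rangle=0$, then $v$ is parallel to $u$ wherever $\chi>0$. Both functions are analytic on the connected set $\{|z|>\rho\}$, so $v=fu$ on all of $X$. The equation gives $\operatorname{div}(|u|^2\nabla f)=0$, and hence $f$ is constant. By first order perturbation theory, $\lambda$ is a simple eigenvalue of $-\Delta+V+W+\tau P$ for small $\tau>0$, with the same eigenfunction $u$.

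Under a sufficiently small bounded perturbation of the potential, a simple eigenvalue moves little, and its eigenfunction moves little in $C^1$. Apply the proposition repeatedly, starting from $V=0$, with tolerances so small that all later changes have little effect on each eigenpair already constructed. In the limit we get a potential $V$ with $\|V\|_s$ as small as we wish, and nowhere vanishing eigenfunctions $u_j$ of $-\Delta+V$ with
\begin{equation}\label{uj}
\lambda_j\to\infty,\qquad\int_X|\nabla\hat u_j|\ge\tfrac12\lambda_j^\alpha .
\end{equation}

\emph{The metric.} Let $h_0$ be the round metric on $S^{k-1}$, and let $R_{il}=\omega_i\partial_l-\omega_l\partial_i$ be the rotation fields. For a symmetric matrix $S$, a direct computation on linear functions gives
$$-\sum_{i,j,l}S_{ij}R_{il}R_{jl}(u\cdot\omega)=\big((k-2)Su+(\operatorname{tr}S)u\big)\cdot\omega .$$
Define $S(x)$ by $(k-2)S+(\operatorname{tr}S)I=V$. Define a metric $h(x)$ on $S^{k-1}$ by $h^{-1}=h_0^{-1}+\sum S_{ij}R_{il}\otimes R_{jl}$. On $M=X\times S^{k-1}\times S^1$ take
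$$g=g_X+h(x)+\frac{\det h_0}{\det h}\,d\varphi^2 .$$
This is a $G^s$ metric, close to the product metric and with the same volume form. The fields $R_{il}$ are divergence free. Therefore $\psi_j=u_j(x)\cdot\omega$ is an eigenfunction of $-\Delta_g$ with eigenvalue $\lambda_j+k-1$.

By the coarea formula, its nodal volume in the product metric is
$$2\pi\int_X\int_{S^{k-1}\cap\hat u_j(x)^\perp}\big(1+|\nabla_x(\hat u_j\cdot\omega)|^2\big)^{1/2}d\omega\,dx\ge c\int_X|\nabla\hat u_j| ,$$
where we used that the derivatives of $\hat u_j$ are orthogonal to $\hat u_j$. By \eqref{param} and \eqref{uj}, this proves the theorem in dimension $d+k+2$. Products with flat tori give all higher dimensions.
\end{proof}

\section{Construction of the weight}
For a symmetric matrix $H$, let $\mu_2(H)$ be its second largest eigenvalue and let $\mu_-(H)=\max(0,-\min\operatorname{spec}H)$. Norms of matrices and derivatives are operator norms.

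\begin{lemm}\label{weight}
There are integers $K\ge2$, $d$ and constants $c,C>0$ such that the following holds with $a=K^{-3\kappa}$. For each $J\ge1$ there are a smooth function $\phi$ on $\{|z|\le1/4\}\subset X$ and a level function $j:\T^d\to\{0,\dots,J-1\}$ such that, at a point $x$ of level $j$, with $r=K^{-j}$:
\begin{itemize}
\item[(a)] $|\phi|\le C$, and the points within distance $cr$ of $x$ have level $j-1$, $j$ or $j+1$;
\item[(b)] $|\nabla\phi|\ge ca^jr^{-1}$, and $|\nabla^l\phi|\le Ca^jr^{-l}$ for $l=1,2,3$;
\item[(c)] $\mu_2(\nabla^2\phi)-\mu_-(\nabla^2\phi)\ge ca^jr^{-2}$.
\end{itemize}
Moreover, the level equals $J-1$ on a fraction at least $K^{-\kappa J}$ of $\T^d$.
\end{lemm}

\begin{proof}
Until $K$ is fixed, constants depend only on $\kappa$. Call $H$ \emph{admissible} if $\mu_2(H)\ge(1+\kappa)\mu_-(H)$ and $\mu_2(H)\ge\|H\|/18$. This property is preserved by direct sums, including sums with zero blocks. It implies $\mu_2-\mu_-\ge c\|H\|$.

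\emph{One generation.} The idea is to use a map $Y$ that is bounded at typical points, by the central limit theorem, although it reaches size $K$ and has second derivatives of size only $1/K$. On $\T^{2K^2}$, with coordinates $x_{l,i}$ for $l=1,2$ and $1\le i\le K^2$, put
$$U_l=\frac1K\sum_i e^{\sqrt{-1}\,x_{l,i}},\qquad U_l'=\frac1K\sum_i e^{2\sqrt{-1}\,x_{l,i}},\qquad Y=(U,\eta U')\in\R^8,\qquad\eta=\frac{\sqrt\kappa}4 .$$
The four eigenvalues of $dU\,dU^T$ are $\frac12(1\pm|U_l'|/K)$. Also $\|dU'\|\le2$, $|Y|\le2K$, $\|dY\|^2\le2$ and $\|D^2Y\|\le2/K$. Let $q=1+|Y|^2$ and $w=q^\kappa$. Then $w\le CK^{2\kappa}$, and
\begin{gather*}
\nabla w=2\kappa q^{\kappa-1}dY^TY,\qquad D^2w=2\kappa q^{\kappa-1}B,\\
B=dY^T\Big(I-2(1-\kappa)\frac{Y\otimes Y}q\Big)dY+Y\cdot D^2Y,\qquad\|B\|\le6 .
\end{gather*}
Suppose that $|Y|\le\ep_1K$. Then $\|dY\|^2\le\frac12+\frac\kappa4+O(\ep_1)$. The middle matrix is at least $-(1-2\kappa)I$, so $\mu_-(B)\le\frac12-\frac34\kappa+O(\ep_1)$. Testing $B$ on the vectors $v$ in the row space of $dU$ with $Y\cdot dYv=0$, a space of dimension at least three, gives $\mu_2(B)\ge\frac12-O(\ep_1)$. We fix $\ep_1=\ep_1(\kappa)$ so that
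\begin{equation}\label{adm}
B\text{ is admissible and }\|B\|\ge\tfrac13\quad\text{whenever }|Y|\le\ep_1K .
\end{equation}
Let $Y_*=(1,0,\dots,0)$ and let $K$ be large. On $\{|Y-Y_*|\le\frac14\}$, \eqref{adm} applies and $|dY^TY|\ge\frac23\cdot\frac34-\frac\eta2\ge\frac14$. As $K\to\infty$, the law of $Y$ converges to a nondegenerate Gaussian. So $|Y-Y_*|\le\frac1{16}$ on a fraction at least $c_0(\kappa)>0$ of the torus.

\emph{All generations.} Take $d=4K^2$, and split the variables of $\T^d$ into two blocks $x^0,x^1\in\T^{2K^2}$. Let $Y_i,q_i,w_i$ be $Y,q,w$ evaluated at $K^ix^{i\bmod2}$. For $l\geq0$ choose a cutoff $0\le\chi_l\le1$ on $\R^8$ that is supported in $\{|Y-Y_*|<\frac18(1+2^{-l})\}$ and equals $1$ on $\{|Y-Y_*|\le\frac18(1+2^{-l-1})\}$, with $|D^m\chi_l|\le C2^{lm}$ for $m\le3$. Set
$$\zeta_0=1,\qquad\zeta_j=\prod_{i=1}^j\chi_{j-i}(Y_i),\qquad\phi=\phi_0+\sum_{i=1}^Ja^i\zeta_{i-1}w_i,\qquad\phi_0=y_1-2|y_3| .$$
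On $\{|z|\le1/4\}$ the function $\phi_0$ has no critical point, and its Hessian on $S^2$ is the positive multiple $-\phi_0$ of the metric. We have $\zeta_j=1$ near $\supp\zeta_{j+1}$, and $|D^m\zeta_j|\le CK^{jm}$ for $m=1,2$. Since $\zeta_j\geq0$, it follows that $|\nabla\zeta_j|\le CK^j\sqrt{\zeta_j}$.

The level of $x$ is the largest $j\le J-1$ with $x\in\supp\zeta_j$. Near such a point,
$$\phi=\phi_0+\sum_{1\le i\le j}a^iw_i+a^{j+1}\zeta_jw_{j+1}.$$
This gives (a) and the upper bounds in (b), with constants depending on $K$. For $j\ge1$, the component of $\nabla\phi$ in the block of $w_j$ has size at least
$$c(aK)^j-C\sum_{i<j}(aK)^i-CaK^{2\kappa}(aK)^j\ge\tfrac c2(aK)^j .$$
For $j=0$ use $\nabla\phi_0$. This proves (b).

For (c), put $H_j=a^jK^{2j}$ and $H'=H_{j+1}\zeta_jq_{j+1}^{\kappa-1}$. Let $A=a^jD^2w_j$, or $A=\nabla^2\phi_0$ if $j=0$, and let $A'=a^{j+1}\zeta_jD^2w_{j+1}$. These two matrices act on different variables. The matrix $A$ is admissible, with norm comparable to $H_j$. By \eqref{adm}, either $A'$ is admissible with norm comparable to $H'$, or $q_{j+1}\ge\ep_1^2K^2$ and
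$$\|A'\|\le CH'\le CK^{-\kappa}H_j.$$
The remaining terms of $\nabla^2\phi$ are small:
\begin{itemize}
\item the earlier generations contribute at most $CH_j/(aK^2)$;
\item $a^{j+1}w_{j+1}\|D^2\zeta_j\|\le CK^{-\kappa}H_j$;
\item $a^{j+1}|\nabla\zeta_j||\nabla w_{j+1}|\le C(aq_{j+1}^\kappa)^{1/2}(H_jH')^{1/2}\le CK^{-\kappa/2}(H_jH')^{1/2}$.
\end{itemize}
So $\nabla^2\phi$ is an admissible matrix of norm at least $c\max(H_j,H')$, plus an error of norm at most $CK^{-\kappa/2}\max(H_j,H')$. This proves (c) for large $K$.

Finally, consider the grid of cubes of side $2\pi K^{-i-2}$ in the block of $Y_i$. On each of them $Y_i$ varies by at most $C/K\le\frac1{16}$. So the cubes on which $|Y_i-Y_*|\le\frac18$ fill a fraction at least $c_0$ of each grid cube of side $2\pi K^{-i}$. Iterating in both blocks, we find that $\zeta_{J-1}=1$ on a fraction at least $c_0^J$ of $\T^d$. Fix $K$ so large that also $c_0\ge K^{-\kappa}$.
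\end{proof}

\section{Construction of the eigenfunctions}
We now prove Proposition \ref{step}. Let $V$ be supported in $\{|z|<\rho_1\}$, and fix $0<\rho_1<\rho_2<\rho_3<\rho_4<\rho_5<1/4$. For a large integer $N$ put
$$J=\Big\lfloor\frac{\theta\log N}{\log K}\Big\rfloor,\qquad\varrho=N^{-\kappa},\qquad\sigma=\varrho^3K^{-J},\qquad G=Na^J\varrho^2,$$
and take $\phi$ from Lemma \ref{weight}. By \eqref{param}, $G$ is at least a positive power of $N$, and
\begin{equation}\label{gain}
\sigma^{-1/(s-1-\kappa)}=o(G).
\end{equation}
Let $\Theta_0=AN\log(z/\rho_3)$ and $\lambda=AN(AN+1)$, so that $(\Delta+\lambda)e^{\Theta_0}=0$. We choose the integer $A$, independently of $N$, so that
\begin{equation}\label{back}
\Re\Theta_0\le N\phi-N\ \text{ for }|z|\le\rho_2,\qquad\Re\Theta_0\ge N\phi+N\ \text{ for }\rho_4\le|z|\le\tfrac14 .
\end{equation}
Unless stated otherwise, constants may depend on $V$, $k$ and $A$, but not on $N$. We write $f=\cO(T)$ if
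$$|\partial^\beta f|\le CT(C/\sigma)^{|\beta|}|\beta|!^{1+\kappa}\quad\text{for all }\beta .$$
Such bounds multiply under products, and they are preserved by uniformly analytic changes of coordinates.

\subsection{Gaussian beams}
\begin{lemm}\label{beam}
Let $x_*$ be a point of level $j$ with $|z|\le\rho_5$. Put $r=K^{-j}$ and $\nu=Na^j$, and let $\mathbf e\in\mathbb C^k$ with $|\mathbf e|\le2$. For large $N$ there are a complex function $\Theta$ and a $\mathbb C^k$-valued function $b$ on $B(x_*,4\varrho r)$ such that:
\begin{itemize}
\item[(i)] $-C_1\nu|w|^2\le\Re\Theta-N\phi\le-c_1\nu|w|^2$, where $|w|=\dist(\cdot,x_*)/r$, and $c_1,C_1>0$ depend only on the constants of Lemma \ref{weight};
\item[(ii)] $|\nabla\Im\Theta|\ge c\nu/r$, and $\Theta,b$ extend holomorphically to a complex $c\varrho r$-neighborhood of the ball, where $|\nabla\Theta|\le C\nu/r$ and $b=\mathbf e+o(1)$;
\item[(iii)] $e^{-\Theta}(\Delta+\lambda-V)(e^\Theta b)=\cO(e^{-cG})$.
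\end{itemize}
\end{lemm}

\begin{proof}
This is the analytic WKB construction; see \cite{Sj} for the method and \cite{O3} for a finite order version. Use the coordinates $x=\exp_{x_*}(rw)$. By Lemma \ref{weight},
$$a^{-j}(\phi-\phi(x_*))=p\cdot w+\tfrac12H(w,w)+O(|w|^3),$$
with $c\le|p|\le C$, $\|H\|\le C$ and $\mu_2(H)-\mu_-(H)\ge c$.

\emph{The phase.} Let $\Lambda=\lambda r^2/\nu^2\le2A^2$. In the span of the top two eigenvectors of $H$, choose $\xi\perp p$ with $|\xi|^2=|p|^2+\Lambda$. Since $|\xi|\ge|p|$,
$$h:=\frac{H(p,p)+H(\xi,\xi)}{|p|^2+|\xi|^2}\in\Big[\frac{\mu_2(H)-\mu_-(H)}2,\ \|H\|\Big].$$
The definition of $h$ is exactly the condition for the existence of a real symmetric $B$ with $B\xi=(H-hI)p$ and $Bp=-(H-hI)\xi$, and we can take $B$ bounded. Put $\zeta=p+i\xi$ and $S=H-hI+iB$. Then $\zeta\cdot\zeta=-\Lambda$ and $S\zeta=0$.

Solve $\nabla\Psi\cdot\nabla\Psi=-\Lambda$ in the rescaled metric by the Cauchy--Kovalevskaya theorem, with $\nabla\Psi(0)=\zeta$ and with data $\zeta\cdot w+\frac12S(w,w)$ on $p^\perp$. This hyperplane is noncharacteristic, since $\zeta\cdot p=|p|^2$. The solution is holomorphic and bounded on a complex ball of fixed radius. Differentiating the equation at $0$ gives $D^2\Psi(0)\zeta=0$, which together with the data forces $D^2\Psi(0)=S$. Put $\Theta=N\phi(x_*)+\nu\Psi$. Then $\Re\Theta-N\phi=-\nu(\frac h2|w|^2+O(|w|^3))$. This gives (i) and the statements about $\Theta$ in (ii).

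\emph{The potential.} In the variable $w'=w/\varrho$ we have $|\partial^\beta V|\le C(C\varrho)^{|\beta|}|\beta|!^{1+\kappa}$. Let $V^\sharp$ be the Taylor polynomial of $V$ of degree $l_0=\lfloor\ep_2N\rfloor$. For $|\beta|\le l_0+1$ the bound is at most $C(C\ep_2^\kappa)^{|\beta|}|\beta|!$. So for small $\ep_2$, $V^\sharp$ is bounded on any prescribed complex ball, and on $\{|w'|\le4\}$
$$|\partial^\beta(V-V^\sharp)|\le Ce^{-cN}|\beta|!^{1+\kappa}.$$
This follows from Taylor's formula for $|\beta|\le l_0$, and from the original bound for $|\beta|>l_0$.

\emph{The amplitude.} With $\hbar=(\nu\varrho)^{-1}$,
$$(\varrho r)^2e^{-\Theta}(\Delta+\lambda-V^\sharp)e^\Theta=\hbar^{-1}T+Q .$$
Here $Q$ has order two and bounded holomorphic coefficients. The operator $T$ is scalar of order one, and it differs from $2\zeta\cdot\partial_{w'}$ by coefficients that are $O(\varrho)$ on bounded complex sets. Straighten its vector field and multiply by an integrating factor $1+o(1)$. This reduces $T$ to $\partial_1$ on a set $\{\sum|v_i|<R\}$, where we take $R$ so large that the set with $R/2$ contains the image of the complex ball $|w'|\le5$.

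Put $b^0=\mathbf e$ and $b^{l+1}=-\int_0^{v_1}Qb^l$, and let $D=R-\sum|v_i|$. If $|b^l|\le M_lD^{-l}$, then Cauchy's estimates give $|Qb^l|\le C(l+1)^2M_lD^{-l-2}$. Integrating, we get $|b^{l+1}|\le C(l+1)M_lD^{-l-1}$. Thus $M_l\le C^{l+1}l!$. Take $b=\sum_{l\le L}\hbar^lb^l$ with $L=\lfloor c/\hbar\rfloor$ and $c$ small. Where $D\geq R/2$, we have $b=\mathbf e+O(\hbar)$ and
$$(\hbar^{-1}T+Q)b=\hbar^LQb^L=O(e^{-c/\hbar}).$$
Since $1/\hbar\ge G$ and $N\geq G$, (ii) and (iii) follow.
\end{proof}

\subsection{Gluing and correction}
\begin{proof}[\textbf{Proof of Proposition \ref{step}}]
Fix $0<\delta_1<1$ with $C_1\delta_1^2\le ac_1/2$. Choose a maximal family of points $x_i$, $i\ge1$, in $\{|z|\le\rho_5\}$ with $\dist(x_i,x_{i'})\ge\delta_1\varrho\min(r_i,r_{i'})$, where $r_i=K^{-j(x_i)}$. Let $B_i=B(x_i,4\varrho r_i)$. For large $N$, intersecting balls have levels that differ by at most one. So each ball meets at most $L_0$ others, where $L_0$ \emph{does not depend on $V$, $k$, $A$ or $N$}.

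Color the balls with $1,\dots,L_0+1$ so that intersecting balls have different colors. Give the color $0$ to $B_0=\{|z|>\rho_1/2\}$. Put $k=2(L_0+2)$, and assign to color $m$ the vector $\mathbf e_m=e_{2m+1}+\sqrt{-1}\,e_{2m+2}$. Let $(\Theta_i,b_i)$ be the beam at $x_i$ with the vector of its color, and let $b_0=\mathbf e_0$.

The \emph{core} of $B_i$ is $B(x_i,\varrho r_i)$ for $i\ge1$, and $\{|z|>\rho_2\}$ for $i=0$. For $i\geq1$ choose cutoffs $\chi_i=\cO(1)$ that equal $1$ on $B(x_i,2\varrho r_i)$ and are supported in $B(x_i,3\varrho r_i)$. Choose a fixed $G^{1+\kappa}$ cutoff $\chi_0$ that vanishes on $\{|z|\le\rho_1\}$ and equals $1$ near the closure of its core. Define
$$u=\Re\sum_{i\ge0}\chi_ie^{\Theta_i}b_i,\qquad E=(\Delta+\lambda-V)u,\qquad m(x)=\max_{i:\,x\in B_i}\Re\Theta_i(x).$$
We claim that
\begin{equation}\label{dom}
\Re\Theta_i(x)\le m(x)-cG\qquad\text{if $x\in B_i$ is outside the core of $B_i$.}
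\end{equation}
If $|z|\le\rho_5$, maximality and Lemma \ref{beam}(i) give an index $i'\geq1$ with $x\in B_{i'}$ and $\Re\Theta_{i'}(x)\ge N\phi(x)-C_1\nu_{i'}\delta_1^2\varrho^2$. For $i\ge1$ we have $\Re\Theta_i(x)\le N\phi(x)-c_1\nu_i\varrho^2$ and $\nu_{i'}\le\nu_i/a$, so the choice of $\delta_1$ gives \eqref{dom}. For $i=0$, use the first inequality of \eqref{back}. If $|z|>\rho_5$, then $i\geq1$, and we use the second.

Fix $x\in X$, and let $D=B(x,\sigma)$ and $m=m(x)$. The indices $i$ for which $\supp\chi_i$ meets $D$ satisfy $D\subset B_i$, so they have distinct colors. On a complex $\sigma$-neighborhood of $D$, each such $\Theta_i$ varies by at most $C\sigma N(aK)^J=C\varrho G$. By Cauchy's estimates, on $D$,
$$e^{\pm\Theta_i}=\cO\big(e^{\pm\Re\Theta_i(x)+o(G)}\big).$$
The function $e^{-\Theta_i}(\Delta+\lambda-V)(\chi_ie^{\Theta_i}b_i)$ is always $\cO(N^C)$ on $D$, and it is $\cO(e^{-cG})$ if $x$ lies in the core of $B_i$. With \eqref{dom}, this gives on $D$
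$$u=\cO(e^{m+o(G)}),\qquad E=\cO(e^{m-cG}).$$

Dividing by $|u|^2$ at this point would cost too much Gevrey regularity, so we use a dual vector instead. Let $*$ be an index attaining $m(x)$. By \eqref{dom}, $\chi_*=1$ on $D$. Take the vectors $b_i,\bar b_i$ for the indices above, together with $\mathbf e_{m'},\bar{\mathbf e}_{m'}$ for the absent colors $m'$. They form a basis of $\mathbb C^k$ that is $o(1)$-close to a fixed one. Let $\beta$ be the member of the dual basis corresponding to $b_*$. It extends boundedly and holomorphically to a complex $c\varrho K^{-J}$-neighborhood of $D$, and
\begin{equation}\label{dual}
\beta\cdot u=\tfrac12e^{\Theta_*}\quad\text{on }D .
\end{equation}
In particular $u$ never vanishes. The real vector $v=2\Re(e^{-\Theta_*}\beta)$ satisfies $v\cdot u=1$ and $v=\cO(e^{-m+o(G)})$. The symmetric matrix
$$W_D=E\otimes v+v\otimes E-(E\cdot u)\,v\otimes v$$
therefore satisfies $W_Du=E$ and $W_D=\cO(e^{-cG})$.

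Glue the $W_D$ by a partition of unity of class $\cO(1)$, subordinate to a cover by balls $D$ with bounded overlap. We obtain $W=\cO(e^{-cG})$ with $(-\Delta+V+W)u=\lambda u$. It vanishes wherever $E$ does, so $W\in\mathcal V$. By \eqref{gain},
$$\|W\|_s\le Ce^{-cG}\sup_l\frac{(C/\sigma)^l}{l!^{\,s-1-\kappa}}\le C\exp\big(-cG+C\sigma^{-1/(s-1-\kappa)}\big)\longrightarrow0 .$$

It remains to estimate $\nabla\hat u$. Let $x$ have level $J-1$ and $|z|\le\rho_2$. By \eqref{dom}, the index $*$ belongs to a beam, and its level is at least $J-2$. By \eqref{dual}, $\Im\Theta_*$ is the argument of $\beta\cdot\hat u$. Also $|\beta\cdot\hat u|\ge c$ at $x$, because $|u(x)|\le Ce^m$. Hence, at $x$,
$$cN(aK)^J\le|\nabla\Im\Theta_*|\le C|\nabla\hat u|+CK^J/\varrho .$$
The last term is negligible, since $Na^J\varrho\to\infty$. By Lemma \ref{weight}, such points form a set of volume at least $cK^{-\kappa J}$. Therefore
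$$\int_X|\nabla\hat u|\ge cNK^{(1-4\kappa)J}\ge cN^{1+(1-4\kappa)\theta}\ge\lambda^\alpha$$
for large $N$. This proves the proposition, and with it Theorem \ref{sharp}.
\end{proof}

\end{document}
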